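\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

\def\CC{{\mathbb C}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cL{{\mathcal L}}
\def\fS{{\mathfrak S}}
\def\fM{{\mathfrak M}}
\def\fm{{\mathfrak m}}
\def\df{\operatorname{def}}
\def\Supp{\operatorname{Supp}}

\begin{document}

\title[Local-global principles in quasi-polynomially many variables]{Local-global principles for polynomials in quasi-polynomially many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11P55; Secondary 11D72, 11D85, 11L07, 14G12}
\keywords{Circle method, minor arcs, Birch's theorem, local-global principles, bounds for exponential sums}

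\begin{abstract}
Birch's local-global principle for a form of degree $d$ needs a number of variables that is exponential in $d$. We show that $d^{O(\log d)}$ variables suffice for the Hardy--Littlewood formula to hold in the $\ell^1$ sense, with a power saving, for every integer polynomial with nonsingular leading form. Such a polynomial therefore represents almost all integers that it represents locally. Moreover, the Hasse principle and weak approximation hold for $f(x)+g(y)=0$, where $f$ and $g$ are arbitrary nonsingular forms in that many variables. Weyl differencing is replaced by a counting inequality for the digits of Taylor coefficients along lines. The major arcs are handled by known bounds towards a conjecture of Cluckers and Nguyen on exponential sums.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Consider $f\in\ZZ[x_1,\ldots,x_n]$ of degree $d\ge 3$. Write $f_d$ for its leading form and $s$ for the dimension of the set of points of $\CC^n$ where $\nabla f_d$ vanishes. For $f=f_d$, Birch \cite{Birch} proved the Hardy--Littlewood formula for the number of zeros of $f$, and with it the smooth Hasse principle, when
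\begin{equation}\label{eq:birch}
n-s>(d-1)2^d .
\end{equation}
Cluckers and Nguyen \cite{CN} expressed the hope that $n-s>2d$ is enough, and conjectured bounds for complete exponential sums which would settle the major arcs in that range. Nguyen \cite{Nguyen} has since settled the major arcs for $n-s>4(d-1)$. The exponential growth in (\ref{eq:birch}) is thus due to the minor arcs alone, where each Weyl differencing step lowers the degree by one and halves the saving.

We treat the minor arcs without differencing. The number of variables then drops to $d^{O(\log d)}$, both for representing almost all integers by $f$ and for the Hasse principle for forms which split into two parts.

\subsection{}\label{sec:notation}
To state the results, put
$$
k=\lceil \log_2(4d^3)\rceil \quad\text{and}\quad L(d)=\binom{d+k-1}{k}.
$$
Our hypothesis on $f$ is
\begin{equation}\label{eq:H}
n-s\ge L(d).
\end{equation}
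One has $L(d)\le d^k\le d^{3\log_2 d+3}$. For example, $L(100)<10^{24}$, while the right side of (\ref{eq:birch}) exceeds $10^{32}$ for $d=100$.

A \emph{weight} for $f$ is a smooth function $W:\RR^n\to\RR_{\ge0}$ with compact support on which $\nabla f_d$ does not vanish. The image of the measure $W(x)\,dx$ under $f_d$ has a smooth, compactly supported density $J_f$. It is positive at $f_d(\xi)$ whenever $W(\xi)>0$. Write $e(z)=\exp(2\pi i z)$ and put
$$
S_{a,q}=q^{-n}\sum_{x\in(\ZZ/q\ZZ)^n}e\Big(\frac{af(x)}{q}\Big),\qquad
\fS_f(N)=\sum_{q\ge1}\ \sum_{a\in(\ZZ/q\ZZ)^\times}S_{a,q}\,e\Big(\frac{-aN}{q}\Big).
$$
The series converges absolutely under (\ref{eq:H}), see Section \ref{sec:major}. For integers $P\ge1$ and $N$, the weighted number of representations of $N$ and its Hardy--Littlewood prediction are
$$
r_f(N)=\sum_{x\in\ZZ^n,\ f(x)=N}W(x/P),\qquad
\rho_f(N)=\fS_f(N)\,J_f(N/P^d)\,P^{n-d}.
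$$

\begin{thm}\label{thm:main}
Suppose that $f$ satisfies (\ref{eq:H}), and let $W$ be a weight for $f$. Then there is $\delta>0$ such that
$$
\sum_{N\in\ZZ}|r_f(N)-\rho_f(N)|\ll P^{n-\delta}.
$$
\end{thm}

Here and below, the implied constants and $\delta$ may depend on the polynomials and the weights, but not on $P$ or $N$. Call $N$ \emph{locally represented} by $f$ if it lies in $f(\ZZ_p^n)$ for every prime $p$.

\begin{cor}\label{cor:almostall}
Suppose that $f$ satisfies (\ref{eq:H}) and that $f_d$ takes a positive value on $\RR^n$. Then there is $\delta>0$ such that all but $O(X^{1-\delta})$ of the locally represented integers in $[1,X]$ lie in $f(\ZZ^n)$.
\end{cor}

\subsection{}
For a polynomial which splits into two parts there are no exceptional values, and we obtain the predicted lower bound for every $N$.

\begin{thm}\label{thm:split}
Let $f$ and $g$ be integer polynomials of degree $d$, in $n$ and $n'$ variables, each satisfying (\ref{eq:H}) and each equipped with a weight. Give $h(x,y)=f(x)+g(y)$ the product weight. Then there is $\delta>0$ such that, uniformly for $N\in\ZZ$,
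$$
r_h(N)\ge \rho_h(N)-O(P^{n+n'-d-\delta}).
$$
\end{thm}

\begin{cor}\label{cor:hasse}
Let $f$, $g$ and $h$ be as in Theorem \ref{thm:split}.
\begin{enumerate}
\item If $f$ and $g$ are forms, then the smooth locus of the hypersurface $f(x)+g(y)=0$ in $\PP^{n+n'-1}_\QQ$ satisfies the Hasse principle and weak approximation.
\item Suppose that $f_d$ takes a positive value on $\RR^n$ and that, for each prime $p$, the reduction of $h$ takes every value modulo $p$ at a noncritical point. Then every large integer is of the form $f(x)+g(y)$ with $x,y$ integral.
\end{enumerate}
\end{cor}

\subsection{}
Let us compare with earlier work. Condition (\ref{eq:birch}) was relaxed by Browning and Prendiville \cite{BP} and recently by Diao and Wurzinger \cite{DW1,DW2}. Closest to Theorem \ref{thm:main} is the work of Destagnol and Sofos on averages over the values of $f$. In \cite{DS1} they count prime values with half as many variables as in (\ref{eq:birch}) and deduce local-global principles for some fibrations, and in \cite{DS2} they treat general arithmetic functions. As far as we know, the conditions in all these works grow exponentially with $d$. Polynomial bounds are classical for diagonal forms, where the exponential sum factors into sums in one variable. Over function fields, Hase-Liu \cite{HL} has reduced the number of variables in Birch's theorem to a quadratic function of $d$.

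\subsection{}
The main step is Proposition \ref{prop:lines}. It says that, for a suitable vector $v$, the number of different polynomials $f(x+tv)\in\ZZ[t]$ is nearly as large as the sizes of their coefficients allow.

To prove it, we write the Taylor coefficients of $f$ in base $P$. Their leading digits are controlled by real analysis. The $i$-th digit of a coefficient, read at $i$ points of a line, carries the same information as $i$ digits of its derivatives, lying at the depths $1,\ldots,i$. This exchange loses nothing on average, and it halves the mean distance to the leading digit. So $O(\log d)$ steps suffice, where Weyl differencing takes $d-1$ steps.

In Section \ref{sec:minor} we combine this with a second moment estimate over all polynomials in $t$. Such estimates are familiar from the study of random polynomials, see e.g.~\cite{SS}. The idea of bounding a set of configurations by means of a few of its slices is in the spirit of the work of Bourgain and of Katz and Tao on the Kakeya problem, see \cite{KT}. The corollaries and Theorem \ref{thm:split} are derived in Section \ref{sec:locglob}.

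\subsection{}
Our results fall short of the condition $n-s>2d$. They also do not give the Hasse principle for forms that do not split, nor the upper bound matching Theorem \ref{thm:split}. Remark \ref{rem:limits} explains the obstacle.

\section{Link with bounds for complete exponential sums}\label{sec:major}

\subsection{}
From now on $f$ satisfies (\ref{eq:H}). Conjecture 1 of \cite{CN} predicts that $S_{a,q}\ll_\varepsilon q^{-(n-s)/d+\varepsilon}$ for $a$ coprime to $q$. We only need the following unconditional bound, which is \cite[Theorem C]{Nguyen} over $\QQ$: for every integer polynomial of degree $d>1$ and every $\varepsilon>0$, one has
$$
S_{a,q}\ll_\varepsilon q^{-\frac{n-s}{2(d-1)}+\varepsilon}\quad\text{when }\gcd(a,q)=1 .
$$
Since $d\ge3$ we have $k\ge7$, and so $L(d)\ge\binom{d+6}{7}\ge\binom{d+6}{2}>8(d-1)$. Hence
\begin{equation}\label{eq:q4}
S_{a,q}\ll q^{-4}.
\end{equation}

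Let $W$ be a weight for $f$, let $P$ be large, and put
$$
Q=P^{1/10},\qquad S(\alpha)=P^{-n}\sum_{x\in\ZZ^n}W(x/P)\,e(\alpha f(x)).
$$
Let $\fM\subset\RR/\ZZ$ consist of the points $a/q+\theta$ with $\gcd(a,q)=1$, $q\le Q$ and $|\theta|\le Q^2P^{-d}$. These arcs are disjoint. Write $\fm$ for the complement of $\fM$.

\begin{lem}\label{lem:major}
Uniformly for $N\in\ZZ$, one has
\begin{equation}\label{eq:major1}
\int_{\fM}S(\alpha)e(-\alpha N)\,d\alpha=P^{-n}\rho_f(N)+O(P^{-d}Q^{-2}).
\end{equation}
Furthermore,
\begin{equation}\label{eq:major2}
\int_{\fM-\fM}|S(\alpha)|\,d\alpha\ll P^{-d}.
\end{equation}
\end{lem}

\begin{proof}
The function $I(\gamma)=\int W(x)e(\gamma f_d(x))\,dx=\int J_f(u)e(\gamma u)\,du$ decays rapidly. Split the sum $S(a/q+\theta)$ into residue classes modulo $q$. Each class gives a Riemann sum of mesh $q/P$ for the function $W(x)e(\theta f(Px))$, whose gradient is $O(1+|\theta|P^d)$. Also $f(Px)=P^df_d(x)+O(P^{d-1})$ on $\Supp W$. Thus, for $q\le P$,
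\begin{equation}\label{eq:approx}
S(a/q+\theta)=S_{a,q}\,I(\theta P^d)+O\big(q(1+|\theta|P^d)/P\big).
\end{equation}

The set $\fM$ has measure $O(Q^4P^{-d})$, and on it the error in (\ref{eq:approx}) is $O(Q^3/P)$. This error contributes $O(P^{-d}Q^{-3})$ to (\ref{eq:major1}). In the main term we complete the sum over $q$ and the integral over $\theta$. By (\ref{eq:q4}) and the decay of $I$, this costs $O(P^{-d}Q^{-2})$. Fourier inversion now gives (\ref{eq:major1}).

The set $\fM-\fM$ is covered by the arcs with $q\le Q^2$ and $|\theta|\le2Q^2P^{-d}$. They have total measure $O(Q^6P^{-d})$, and on them the error in (\ref{eq:approx}) is $O(Q^4/P)=O(Q^{-6})$. The main terms contribute $O(P^{-d})$ by (\ref{eq:q4}). This proves (\ref{eq:major2}).
\end{proof}

\subsection{}
By (\ref{eq:q4}) and the Chinese Remainder Theorem, $\fS_f(N)=\prod_p\sigma_p(N)$, where
$$
\sigma_p(N)=\lim_{m\to\infty}p^m\mu_p\{x\in\ZZ_p^n\mid f(x)\equiv N\bmod p^m\}=1+O(p^{-3})
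$$
and $\mu_p$ is the Haar probability measure. In particular $0\le\fS_f(N)\ll1$, and there is $p_0\ge2$ such that
\begin{equation}\label{eq:p0}
\fS_f(N)\ge\frac12\prod_{p\le p_0}\sigma_p(N)\quad\text{for all }N.
\end{equation}
We record two standard lower bounds.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item If $x\in\ZZ_p^n$ satisfies $f(x)=N$ and $\nabla f(x)$ has $p$-adic order $\ell<\infty$, then $\sigma_p(N)\ge p^{-(\ell+1)n}$.
\item There is $c>0$ such that, for $1\le Y\le X$, the number of locally represented $N\in[1,X]$ with $\fS_f(N)<1/Y$ is $O(XY^{-c})$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), write $f(x+p^{\ell+1}y)=N+p^{2\ell+1}F(y)$. Then $F$ lies in $\ZZ_p[y]$ and reduces modulo $p$ to a nonzero linear form. By Hensel's lemma, $F$ maps the Haar measure of $\ZZ_p^n$ to that of $\ZZ_p$. So the ball $x+p^{\ell+1}\ZZ_p^n$ contributes $p^{2\ell+1-(\ell+1)n}$ to $\sigma_p(N)$.

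For (2), recall that $f$ has finitely many critical values, all algebraic. By the Nullstellensatz there is a nonconstant $R\in\ZZ[T]$ such that $R(f)$ lies in the ideal of $\ZZ[x]$ generated by the partial derivatives of $f$. By (1) and (\ref{eq:p0}), every locally represented $N$ satisfies
$$
\fS_f(N)\gg\prod_{p\le p_0}|R(N)|_p^{\,n}.
$$
Put $c=1/(np_0\deg R)$. If $\fS_f(N)<1/Y$, then for some $p\le p_0$ the integer $N$ lies within $O(Y^{-c})$ of a root of $R$ in $\overline{\QQ}_p$. For each $p$ and each root, such integers lie in one residue class to a modulus $\gg Y^c$. This gives (2).
\end{proof}

\section{Counting restrictions to lines}\label{sec:lines}

In this section we prove the result which replaces Weyl differencing. For fixed $v$ and $|x|\ll P$, the coefficient of $t^l$ in $f(x+tv)$ is $O(P^{d-l})$. So at most $O(P^{d(d+1)/2})$ polynomials arise in this way.

\begin{prop}\label{prop:lines}
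There is $v\in\ZZ^n$ with the following property. For each $C>0$ there is $\delta>0$ such that, for all large integers $P$ and all sets $A\subset\ZZ^n\cap[-CP,CP]^n$ with $\#A\ge P^{n-\delta}$, one has
$$
\#\{f(x+tv)\in\ZZ[t]\mid x\in A\}\ge P^{\frac{d(d+1)}2-\frac1{11}}.
$$
\end{prop}

The proof uses three lemmas. Given $v_1,\ldots,v_k\in\ZZ^n$, define $\varphi_a$ and $\Phi_a$ in $\ZZ[x]$, for $a\in\NN^k$, by
$$
f\Big(x+\sum_{j=1}^k t_jv_j\Big)=\sum_a\varphi_a(x)t^a,\qquad
f_d\Big(x+\sum_{j=1}^k t_jv_j\Big)=\sum_a\Phi_a(x)t^a .
$$
Here $\NN$ contains $0$, and we write $|a|=a_1+\cdots+a_k$. The polynomial $\varphi_a$ has degree at most $d-|a|$, and $\Phi_a$ is its homogeneous part of degree $d-|a|$. There are exactly $L(d)$ indices $a$ with $|a|\le d-1$.

The first lemma is a variant of the results of Harris, Mazur and Pandharipande \cite{HMP} and Starr \cite{Starr} on the moduli of linear sections of a hypersurface. We include the short proof.

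\begin{lem}\label{lem:indep}
One can choose $v_1,\ldots,v_k\in\ZZ^n$ such that the vectors $\nabla\Phi_a(x)$ with $|a|\le d-1$ are linearly independent for some $x\in\ZZ^n$.
\end{lem}

\begin{proof}
Write $L=L(d)$. For $w=(w_0,\ldots,w_k)\in\CC^{n(k+1)}$, let $\Psi_a(w)\in\CC^n$ be the coefficient of $t^a$ in $(\nabla f_d)(w_0+\sum_jt_jw_j)$. Then $\nabla\Phi_a(x)=\Psi_a(x,v_1,\ldots,v_k)$. For nonzero $\beta\in\CC^L$, consider the cone
$$
Z_\beta=\Big\{w\ \Big|\ \sum_{|a|\le d-1}\beta_a\Psi_a(w)=0\Big\}.
$$
For $c\in\CC^k$ and $u\in\CC^n$ one has $\Psi_a(u,c_1u,\ldots,c_ku)=m_ac^a\,\nabla f_d(u)$, where $m_a>0$ is the coefficient of $t^a$ in $(1+\sum_j t_j)^{d-1}$. Choose $c$ with $\sum_a\beta_am_ac^a\ne0$. Then $Z_\beta$ meets the $n$-dimensional linear space $\{(u,c_1u,\ldots,c_ku)\}$ in a set of dimension $s$. Every irreducible component of $Z_\beta$ contains the origin, so $Z_\beta$ has codimension at least $n-s\ge L$.

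It follows that the union of the $Z_\beta$, for $\beta\in\PP^{L-1}$, lies in a proper algebraic subset of $\CC^{n(k+1)}$. Any integral point outside this subset is as required.
\end{proof}

\subsection{}\label{sec:digits}
Fix $v_1,\ldots,v_k$ as in Lemma \ref{lem:indep}. A \emph{digit} is a pair $(a,i)$ with $a\in\NN^k$ and $1\le i\le d-|a|$. We call $i$ its \emph{depth}. For an integer $P\ge2$, its \emph{value} at $x\in\ZZ^n$ is
$$
\big\lfloor \varphi_a(x)/P^{\,d-|a|-i}\big\rfloor .
$$
Thus the value records the expansion of $\varphi_a(x)$ in base $P$ down to the $i$-th place from the top. For $i=d-|a|$ it equals $\varphi_a(x)$.

A \emph{system} is a set $\cA$ of digits such that $(a,i)\in\cA$ with $i>1$ implies $(a,i-1)\in\cA$. Write $\cA_m$ for the subsystem of digits of depth at most $m$, so that $\cA_0=\emptyset$ and $\cA_d=\cA$. Write $\cA(x)$ for the tuple of values at $x$ of the digits in $\cA$, and $\cA(A)=\{\cA(x)\mid x\in A\}$ for $A\subset\ZZ^n$. Put
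$$
\Theta(\cA)=\sum_{(a,i)\in\cA}(i-1).
$$

We consider sequences of pairs $(P,A)$ in which $P$ is an integer tending to infinity and $A\subset\ZZ^n$. All $o(1)$ terms refer to such a sequence. Call the sequence, or simply $A$, \emph{large} if $A\subset[-CP,CP]^n$ for some fixed $C$ and $\#A\ge P^{n-o(1)}$. The \emph{defect} of a system $\cA$ is
$$
\df(\cA)=\sup\ \limsup\big(\#\cA-\log_P\#\cA(A)\big),
$$
where the supremum is over all large sequences. In particular,
$$
\#\cA(A)\ge P^{\#\cA-\df(\cA)-o(1)}\quad\text{for every large }A.
$$

\begin{lem}\label{lem:base}
For every system $\cA$ one has $\df(\cA)\le\Theta(\cA)$.
\end{lem}

\begin{proof}
Put $I=\{a\mid(a,1)\in\cA\}$ and $\ell=\#I$. We may assume that $\ell\ge1$. Since $\#\cA-\ell\le\Theta(\cA)$ and $\#\cA(A)\ge\#\cA_1(A)$, it suffices to show that $\#\cA_1(A)\ge P^{\ell-o(1)}$ for large $A$.

By Lemma \ref{lem:indep}, the Jacobian matrix of $\Phi=(\Phi_a)_{a\in I}$ has an $\ell\times\ell$ minor $\Delta$ which is a nonzero polynomial. Attach to each $x\in A$ the cube $x/P+[0,1/P)^n$. These cubes are disjoint and lie in a fixed box $B$.

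Fix $\eta\in(0,1)$, and discard $x$ if its cube meets the set where $|\Delta|\le P^{-\eta}$. For large $P$, the discarded cubes lie in the subset of $B$ where $|\Delta|\le2P^{-\eta}$. This subset has volume $O(P^{-c\eta})$ for some $c>0$ depending only on $\Delta$. So at least half of $A$ remains when $P$ is large.

On the cube of $x$ one has $\Phi_a=\varphi_a(x)/P^{d-|a|}+O(1/P)$. Hence the cubes of the remaining points with a given value of $\cA_1(x)$ lie in a set
$$
\{u\in B\mid |\Delta(u)|>P^{-\eta},\ \Phi(u)\in B'\},
$$
where $B'\subset\RR^\ell$ is a cube of side $O(1/P)$. Fix the $n-\ell$ coordinates that do not correspond to columns of $\Delta$. In the other $\ell$ coordinates, $\Phi$ has Jacobian $\Delta$, and by B\'ezout's theorem each of its fibres has $O(1)$ points with $\Delta\neq0$. By the change of variables formula, the displayed set has volume $O(P^{\eta-\ell})$.

So each value of $\cA_1$ is taken at $O(P^{n-\ell+\eta})$ remaining points, and $\#\cA_1(A)\ge P^{\ell-\eta-o(1)}$. As $\eta$ is arbitrary, the lemma follows.
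\end{proof}

\subsection{}
For $0\le j\le k$, say that $\cA$ has \emph{level} $j$ if $a_{j+1}=\cdots=a_k=0$ for all $(a,i)\in\cA$. Let $\mathbf e_j\in\NN^k$ be the $j$-th unit vector. For $1\le j\le k$ and $\cA$ of level $j-1$, put
$$
\partial_j\cA=\{(a+l\mathbf e_j,\ i-l)\mid(a,i)\in\cA,\ 0\le l<i\}.
$$
This is a system of level $j$. Since $a_j=0$, different triples $(a,i,l)$ give different digits. Therefore
\begin{equation}\label{eq:sizes}
\#\partial_j\cA=\sum_{(a,i)\in\cA}i,\qquad
\Theta(\partial_j\cA)=\sum_{(a,i)\in\cA}\frac{i(i-1)}2 .
\end{equation}
Put $\lambda_m=\frac1m-\frac1{m+1}$ for $1\le m<d$ and $\lambda_d=\frac1d$, so that
\begin{equation}\label{eq:lambda}
\sum_{m=i}^d\lambda_m=\frac1i\quad\text{for }1\le i\le d.
\end{equation}
The following inequality is the key to the paper. Below, $\partial_j\cA_m$ means $\partial_j(\cA_m)$.

\begin{lem}\label{lem:key}
Let $1\le j\le k$ and let $\cA$ be a system of level $j-1$. Then
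$$
\df(\cA)\le\sum_{m=1}^d\lambda_m\,\df(\partial_j\cA_m).
$$
\end{lem}

\begin{proof}
Let $A\subset[-CP,CP]^n$ be large, and put $E=\cA(A)$.

\smallskip
\emph{Step 1: making the branching uniform.} For $x\in A$ and $0\le m\le d$, let $\nu_m(x)$ be the number of elements of $E$ which agree with $\cA(x)$ on the digits of $\cA_m$. Then $\nu_0(x)=\#E\ll P^n$ and $\nu_d(x)=1$. Divide $A$ into $O((\log P)^d)$ classes according to the dyadic sizes of the $\nu_m(x)$. We find a large subset $A'\subset A$ and powers of two $K_0,\ldots,K_d$ such that
$$
K_m\le\nu_m(x)<2K_m\quad\text{for all }x\in A'\text{ and all }m.
$$
Put $B_m=2K_{m-1}/K_m$. An element of $\cA_{m-1}(A')$ has fewer than $2K_{m-1}$ extensions in $E$, and an element of $\cA_m(A')$ has at least $K_m$. Hence
\begin{equation}\label{eq:branch}
\text{each element of $\cA_{m-1}(A')$ has at most $B_m$ extensions in $\cA_m(A')$.}
\end{equation}
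Moreover,
\begin{equation}\label{eq:prodB}
B_1\cdots B_d=2^dK_0/K_d\le2^d\,\#E.
\end{equation}

\smallskip
\emph{Step 2: finding collinear points.} Let $\Omega=\ZZ^n\cap[-(C+1)P,(C+1)P]^n$. Put $\kappa=\#A'/\#\Omega$ and $T=\lceil d^2\kappa^{-d}\rceil$. Then $\kappa=P^{-o(1)}$ and $T=P^{o(1)}$. For large $P$ we thus have $A'-tv_j\subset\Omega$ whenever $1\le t\le T$.

Choose $x\in\Omega$ and $t_1,\ldots,t_d\in\{1,\ldots,T\}$ uniformly and independently. The probability that $x+t_1v_j\in A'$ is $\kappa$. By H\"older's inequality in $x$, the probability that all $d$ points $x+t_\mu v_j$ lie in $A'$ is at least $\kappa^d$. The probability that two of the $t_\mu$ coincide is at most $d^2/(2T)\le\kappa^d/2$. So we can fix distinct $t_1,\ldots,t_d$ for which
$$
A''=\{x\in\Omega\mid x+t_\mu v_j\in A'\text{ for }\mu=1,\ldots,d\}
$$
has at least $\frac12\kappa^d\,\#\Omega$ elements. Thus $A''$ is large.

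\smallskip
\emph{Step 3: interpolation.} We claim that, for $1\le m\le d$,
\begin{equation}\label{eq:claim}
\#(\partial_j\cA_m)(A'')\le P^{o(1)}\,B_m^{\,m}\cdot\#(\partial_j\cA_{m-1})(A'').
\end{equation}
Let $(a,i)\in\cA$. As $a_j=0$, we have $\varphi_a(x+tv_j)=\sum_{l\ge0}\varphi_{a+l\mathbf e_j}(x)t^l$. Hence, for $x\in\Omega$ and $1\le t\le T$,
\begin{equation}\label{eq:taylor}
\varphi_a(x+tv_j)=\sum_{l=0}^{i-1}\varphi_{a+l\mathbf e_j}(x)\,t^l+O\big(P^{\,d-|a|-i+o(1)}\big).
\end{equation}
The digit $(a,i)$ and the $i$ digits $(a+l\mathbf e_j,i-l)$ are all defined with the same denominator $P^{d-|a|-i}$.

Let $x$ run over the points of $A''$ with a given value of $(\partial_j\cA_{m-1})(x)$. By (\ref{eq:taylor}), applied to the digits of $\cA_{m-1}$, there are $P^{o(1)}$ possibilities for each of the tuples $\cA_{m-1}(x+t_\mu v_j)$. The points $x+t_\mu v_j$ lie in $A'$. So, by (\ref{eq:branch}), there are at most $P^{o(1)}B_m^{\,m}$ possibilities for
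$$
\big(\cA_m(x+t_1v_j),\ldots,\cA_m(x+t_mv_j)\big).
$$
Fix one of them, and let $(a,m)\in\cA$ be a digit of depth $m$. By (\ref{eq:taylor}), the values of the polynomial $\sum_{l<m}\varphi_{a+l\mathbf e_j}(x)t^l$ at $t_1,\ldots,t_m$ are then fixed up to an error $O(P^{d-|a|-m+o(1)})$. These are $m$ distinct integers of size $P^{o(1)}$. By Lagrange interpolation, the coefficients are fixed up to an error of the same form.

So there are $P^{o(1)}$ possibilities for the values at $x$ of the digits $(a+l\mathbf e_j,m-l)$ with $0\le l<m$. These digits, for all $(a,m)\in\cA$, make up $\partial_j\cA_m\setminus\partial_j\cA_{m-1}$. This proves (\ref{eq:claim}).

\smallskip
\emph{Step 4: averaging.} Let $c_i$ be the number of digits of depth $i$ in $\cA$, and put $b_i=c_i-\log_PB_i$. Iterating (\ref{eq:claim}) gives
$$
\#(\partial_j\cA_m)(A'')\le P^{o(1)}\prod_{i=1}^mB_i^{\,i},
$$
while $\#\partial_j\cA_m=\sum_{i\le m}ic_i$ by (\ref{eq:sizes}). Since $A''$ is large, we obtain
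$$
\sum_{i=1}^m i\,b_i\le\df(\partial_j\cA_m)+o(1).
$$
Multiply by $\lambda_m>0$ and sum over $m$. By (\ref{eq:lambda}), the left side becomes $\sum_{i=1}^db_i$. Together with (\ref{eq:prodB}), this yields
$$
\#\cA-\log_P\#E\le\sum_{i=1}^db_i+o(1)\le\sum_{m=1}^d\lambda_m\,\df(\partial_j\cA_m)+o(1).
$$
The lemma follows by taking the supremum over all large sequences.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lines}]
We first show, by descending induction on $j$, that
\begin{equation}\label{eq:contract}
\df(\cA)\le2^{\,j-k}\,\Theta(\cA)\quad\text{for every system $\cA$ of level $j$.}
\end{equation}
For $j=k$ this is Lemma \ref{lem:base}. Suppose that it holds for some $j\ge1$, and let $\cA$ have level $j-1$. By Lemma \ref{lem:key}, (\ref{eq:sizes}) and (\ref{eq:lambda}),
$$
\df(\cA)\le2^{j-k}\sum_{m=1}^d\lambda_m\,\Theta(\partial_j\cA_m)
=2^{j-k}\sum_{(a,i)\in\cA}\frac1i\cdot\frac{i(i-1)}2=2^{j-1-k}\,\Theta(\cA).
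$$
This proves (\ref{eq:contract}).

Now take $v=v_1$ and consider the system of level $1$
$$
\cL=\{(l\mathbf e_1,i)\mid0\le l<d,\ 1\le i\le d-l\}.
$$
The tuple $\cL(x)$ and the polynomial $f(x+tv)$ determine each other, because the coefficient of $t^d$ is the constant $f_d(v)$. We have $\#\cL=d(d+1)/2$ and $\Theta(\cL)=\binom{d+1}3\le d^3/6$. As $2^k\ge4d^3$, inequality (\ref{eq:contract}) gives $\df(\cL)\le1/12$.

Suppose that the proposition fails for some $C$. Then there are counterexamples $(P,A)$ with $\delta\to0$ and $P\to\infty$. They form a large sequence, which shows that $\df(\cL)\ge1/11$. This is a contradiction.
\end{proof}

\section{The minor arcs}\label{sec:minor}

In this section we prove Theorem \ref{thm:main}. Keep $Q$, $\fM$ and $\fm$ from Section \ref{sec:major}, and put $T=\lfloor P/Q\rfloor$. Let $w:\ZZ\to[-1,1]$ be supported on $O(P^d)$ integers. Put $\widehat w(\alpha)=\sum_Nw(N)e(-\alpha N)$, so that
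\begin{equation}\label{eq:parseval}
\int_{\RR/\ZZ}|\widehat w(\alpha)|^2\,d\alpha\ll P^d.
\end{equation}
We have $w=w^\sharp+w^\flat$, where
$$
w^\sharp(N)=\int_\fM\widehat w(\alpha)e(\alpha N)\,d\alpha,\qquad
w^\flat(N)=\int_\fm\widehat w(\alpha)e(\alpha N)\,d\alpha .
$$
For a polynomial $F\in\ZZ[t]$, put
$$
Y(F)=\frac1T\sum_{t=1}^Tw^\flat(F(t)).
$$
We first show that $Y(F)$ is small for most $F$.

\begin{lem}\label{lem:second}
Fix $C\ge1$ and $c_d\in\ZZ$. Let $F=c_0+c_1t+\cdots+c_dt^d$ run over the integer polynomials with $|c_l|\le CP^{d-l}$ for $l<d$. Then
$$
\sum_F|Y(F)|^2\ll P^{d(d+1)/2}\,Q^{-1}.
$$
\end{lem}

\begin{proof}
For $\alpha\in\RR/\ZZ$, let $U(\alpha)$ be the number of integers $u$ with $|u|<T$ and $\|\alpha u\|\le2P^{1-d}$. Here $\|\cdot\|$ is the distance to the nearest integer. We claim that
\begin{equation}\label{eq:U}
U(\alpha)\ll T/Q\quad\text{for }\alpha\in\fm.
\end{equation}
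This is clear if only $u=0$ is counted. Otherwise, let $q$ be the least positive $u$ that is counted, and write $\alpha=a/q+\theta$ with $|q\theta|\le2P^{1-d}$. Then $\gcd(a,q)=1$ by minimality. If $|u|<T$ and $|\alpha u-b|\le2P^{1-d}$ with $b\in\ZZ$, then $|au-bq|\le4TP^{1-d}<1$. So $au=bq$, whence $q$ divides $u$ and $|u\theta|\le2P^{1-d}$. Since $\alpha\in\fm$, either $q>Q$ or $|\theta|>Q^2P^{-d}$. In the first case $U(\alpha)\le1+2T/Q$, and in the second $U(\alpha)\le1+4P/Q^2$. This proves (\ref{eq:U}).

Choose a Schwartz function $\psi\ge0$ on $\RR$ with $\psi\ge1$ on $[-C,C]$ and with Fourier transform supported in $[-1,1]$. For $X\ge1$, Poisson summation shows that $\sum_{c\in\ZZ}\psi(c/X)e(c\beta)$ is $O(X)$, and that it vanishes unless $\|\beta\|\le1/X$.

Fix $c_2,\ldots,c_{d-1}$. Insert the factor $\psi(c_0/P^d)\psi(c_1/P^{d-1})$, expand the square, and sum over all $c_0,c_1\in\ZZ$. We find
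$$
\sum_{c_0,c_1}|Y(F)|^2\ll\frac{P^{2d-1}}{T^2}\sum_{t,t'=1}^T\iint|\widehat w(\alpha)|\,|\widehat w(\alpha')|\,d\alpha\,d\alpha',
$$
where the integral is over $\alpha,\alpha'\in\fm$ with
$$
\|\alpha-\alpha'\|\le P^{-d}\quad\text{and}\quad\|\alpha t-\alpha't'\|\le P^{1-d}.
$$
By symmetry we may replace $|\widehat w(\alpha)||\widehat w(\alpha')|$ by $|\widehat w(\alpha)|^2$. As $t'\le P$, the two conditions imply $\|\alpha(t-t')\|\le2P^{1-d}$. Integrating over $\alpha'$, and using (\ref{eq:parseval}) and (\ref{eq:U}), we get
$$
\sum_{c_0,c_1}|Y(F)|^2\ll P^{2d-1}\cdot P^{-d}\int_\fm|\widehat w(\alpha)|^2\,\frac{U(\alpha)}T\,d\alpha\ll P^{2d-1}Q^{-1}.
$$
Summing over $c_2,\ldots,c_{d-1}$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $P$ is large. Let $w(N)\in\{-1,0,1\}$ be the sign of $r_f(N)-\rho_f(N)$. It vanishes unless $|N|\ll P^d$. By (\ref{eq:major1}),
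\begin{align*}
P^{-n}\sum_xW(x/P)\,w^\sharp(f(x))&=\sum_Nw(N)\int_\fM S(\alpha)e(-\alpha N)\,d\alpha\\
&=P^{-n}\sum_Nw(N)\rho_f(N)+O(Q^{-2}).
\end{align*}
Since $\sum_xW(x/P)w(f(x))=\sum_Nw(N)r_f(N)$, it follows that
\begin{equation}\label{eq:reduce}
\sum_N|r_f(N)-\rho_f(N)|=\sum_xW(x/P)\,w^\flat(f(x))+O(P^nQ^{-2}).
\end{equation}

We need a mean square bound for $w^\flat(f(x))$. Choose a weight $W_1$ for $f$ which equals $1$ on a neighbourhood $V$ of $\Supp W$, and let $S_1(\alpha)$ be the corresponding exponential sum. By (\ref{eq:parseval}), and by (\ref{eq:major2}) for $W_1$,
\begin{align*}
P^{-n}\sum_xW_1(x/P)\,|w^\sharp(f(x))|^2
&=\int_\fM\int_\fM\widehat w(\alpha)\overline{\widehat w(\alpha')}\,S_1(\alpha-\alpha')\,d\alpha\,d\alpha'\\
&\le\int_\fM|\widehat w|^2\cdot\int_{\fM-\fM}|S_1|\ \ll\ 1 .
\end{align*}
As $|w|\le1$, this gives
\begin{equation}\label{eq:L2}
\sum_{x\in\ZZ^n\cap PV}|w^\flat(f(x))|^2\ll P^n .
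\end{equation}

Take $v$ from Proposition \ref{prop:lines}, and put $F_x(t)=f(x+tv)$. In the sum on the right of (\ref{eq:reduce}), replace $x$ by $x+tv$ and average over $1\le t\le T$. The difference $W((x+tv)/P)-W(x/P)$ is $O(1/Q)$, and it vanishes unless $x+tv\in PV$. So (\ref{eq:L2}) and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:shift}
\sum_N|r_f(N)-\rho_f(N)|=\sum_xW(x/P)\,Y(F_x)+O(P^nQ^{-1}),
\end{equation}
as well as
\begin{equation}\label{eq:YL2}
\sum_xW(x/P)\,|Y(F_x)|^2\ll P^n .
\end{equation}

Put $\eta=1/250$, and let
$$
A=\{x\in\ZZ^n\mid W(x/P)>0,\ |Y(F_x)|>P^{-\eta}\}.
$$
The polynomials $F_x$ with $x\in A$ belong to a family as in Lemma \ref{lem:second}, with $c_d=f_d(v)$. Hence
$$
\#\{F_x\mid x\in A\}\ll P^{\frac{d(d+1)}2-\frac1{10}+2\eta}.
$$
Now $\frac1{10}-2\eta>\frac1{11}$. So Proposition \ref{prop:lines} forces $\#A<P^{n-\delta_0}$ for large $P$, with a fixed $\delta_0>0$. By (\ref{eq:YL2}) and the Cauchy--Schwarz inequality, the points of $A$ contribute $O(P^{n-\delta_0/2})$ to (\ref{eq:shift}). The other points contribute $O(P^{n-\eta})$. The theorem follows with $\delta=\min(\eta,\delta_0/2)$.
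\end{proof}

\section{The local-global principles}\label{sec:locglob}

In this last section we deduce the remaining results of the introduction from Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:almostall}]
Choose $\xi\in\RR^n$ with $f_d(\xi)=1$. By Euler's identity, $\nabla f_d$ does not vanish on the segment $\{\tau\xi\mid\frac12\le\tau\le1\}$. Take a weight which is positive on this segment. Then $J_f\gg1$ on $[2^{-d},1]$.

Let $X$ be large, put $P=\lceil X^{1/d}\rceil$, and let $\delta<1$ be as in Theorem \ref{thm:main}. If $N\in(X/2,X]$ satisfies $\fS_f(N)\ge P^{-\delta/2}$, then $\rho_f(N)\gg P^{n-d-\delta/2}$. By Theorem \ref{thm:main}, only $O(P^{d-\delta/2})$ such integers have $r_f(N)=0$. By Lemma \ref{lem:local}(2), only $O(XP^{-c\delta/2})$ locally represented $N\le X$ have $\fS_f(N)<P^{-\delta/2}$. Summing over dyadic intervals proves the corollary, with a smaller $\delta$.
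\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
For nonnegative real numbers $r,r',\rho,\rho'$ one has
$$
rr'\ge\min(r,\rho)\min(r',\rho')\ge\rho\rho'-\rho|r'-\rho'|-\rho'|r-\rho| .
$$
Apply this to each term of $r_h(N)=\sum_{M\in\ZZ}r_f(M)r_g(N-M)$. We have $0\le\rho_f\ll P^{n-d}$ and $0\le\rho_g\ll P^{n'-d}$. So Theorem \ref{thm:main}, for $f$ and for $g$, gives
$$
r_h(N)\ge\sum_M\rho_f(M)\rho_g(N-M)-O(P^{n+n'-d-\delta})
$$
for some $\delta\in(0,1)$. The sum on the right equals
\begin{equation}\label{eq:conv}
P^{n+n'-2d}\sum_M\fS_f(M)\,\fS_g(N-M)\,K(M/P^d),
\end{equation}
where $K(u)=J_f(u)J_g(N/P^d-u)$. The support and the derivative of $K$ are bounded uniformly in $N$, and $\int K=J_h(N/P^d)$. Hence $\sum_Me(\beta M)K(M/P^d)$ equals $P^dJ_h(N/P^d)+O(1)$ for $\beta\in\ZZ$. For other $\beta$ it is $O(1/\|\beta\|)$, by partial summation.

Expand the two singular series in (\ref{eq:conv}), with fractions $a/q$ and $a'/q'$. By (\ref{eq:q4}), the pairs of distinct fractions contribute
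$$
\ll\sum_{q,q'}(qq')\cdot(qq')^{-4}\cdot(qq')\ll1
$$
to the sum over $M$. The complete sum of $h$ at $a/q$ is the product of those of $f$ and $g$. So the pairs of equal fractions contribute $\fS_h(N)J_h(N/P^d)P^d+O(1)$. Thus (\ref{eq:conv}) equals $\rho_h(N)+O(P^{n+n'-2d})$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hasse}]
Note that $h$ itself satisfies (\ref{eq:H}), so that Section \ref{sec:major} applies to it.

For (1), let nonsingular zeros $z_\infty=(\xi,\xi')\in\RR^{n+n'}$ and $z_p\in\ZZ_p^{n+n'}$ of $h$ be given, for all primes $p$. Let $\Sigma$ be a finite set of primes. Near $z_\infty$ the real zeros of $h$ form a manifold of codimension one, while the conditions $\nabla f(x)=0$ and $\nabla g(y)=0$ each define an algebraic set of codimension at least two. After moving $z_\infty$ slightly, we may thus suppose that $\nabla f(\xi)\ne0$ and $\nabla g(\xi')\ne0$.

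Let $D$ be a high power of $\prod_{p\in\Sigma}p$. Choose $b\in\ZZ^{n+n'}$ with $b\equiv z_p\bmod D\ZZ_p$ for all $p\in\Sigma$, and put $\tilde h(z)=h(Dz+b)$. This polynomial splits into two parts, with leading forms $D^df$ and $D^dg$. For every prime $p$ it has the nonsingular zero $(z_p-b)/D$ in $\ZZ_p^{n+n'}$. So $\fS_{\tilde h}(0)>0$, by (\ref{eq:p0}) and Lemma \ref{lem:local}(1).

Take weights which are positive at $\xi$ and $\xi'$ and are supported close to these points. Since $f(\xi)+g(\xi')=0$, we have $J_{\tilde h}(0)>0$. For large $P$, Theorem \ref{thm:split} now gives an integral zero $z$ of $\tilde h$ with $z/P$ close to $z_\infty$. The zero $Dz+b$ of $h$ defines a rational point which is as close as we wish to $z_\infty$, and to $z_p$ for $p\in\Sigma$, in projective space. In particular it is a smooth point.

For (2), we have $\fS_h(N)\gg1$ for all $N$, by (\ref{eq:p0}), Hensel's lemma, and Lemma \ref{lem:local}(1) with $\ell=0$. Choose $\xi'$ with $\nabla g_d(\xi')\neq0$ and $g_d(\xi')<1$, and then $\xi$ with $f_d(\xi)=1-g_d(\xi')$. By Euler's identity, $\nabla f_d(\xi)\ne0$. With weights that are positive at $\xi$ and $\xi'$, we have $J_h(1)>0$. Theorem \ref{thm:split} with $P=\lceil N^{1/d}\rceil$ then gives $r_h(N)>0$ for all large $N$.
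\end{proof}

\begin{rem}\label{rem:limits}
Step 2 in the proof of Lemma \ref{lem:key} needs $d$ collinear points in the given set. These are easy to find in a set of density $P^{-o(1)}$. A single fibre of $f$ is expected to have density about $P^{-d}$, and a set of that density need not contain even three collinear points, as the integral points on a sphere show. This is why Theorem \ref{thm:main} says nothing about an individual $N$, and why Theorem \ref{thm:split} needs a splitting and gives only a lower bound. We do not know whether Birch's theorem itself holds under (\ref{eq:H}), nor whether $L(d)$ can be replaced by a polynomial in $d$ in Theorem \ref{thm:main}.
\end{rem}

\end{document}
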